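\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\pk}{\mathfrak a}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}

\title{Logarithmic correlations of loop-erased returns\\ and sandpile heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
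We count the neighbors of a lattice point whose loop-erased walks to the boundary pass through that point. We prove that the joint moments of these counts have conformally covariant scaling limits after a logarithmic renormalization. The same holds for all height probabilities of the planar Abelian sandpile, at any number of points. In particular, the covariance of two heights at distance $r$ in $\Z^2$ is asymptotic to $-9(\log r)^2/(2\pi^4r^4)$, as predicted by logarithmic conformal field theory.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}
Let $D$ be a bounded simply connected domain and let $V_N\subset\Z^2$ approximate $N\cdot D$. The branches of the wired uniform spanning tree of $V_N$ are radial loop-erased random walks (LERW). Lawler and Viklund \cite{LV1,LV2} showed that the number of steps of such a walk has a conformally covariant limit, the $5/4$-dimensional Minkowski content of SLE$_2$. In the radial case they cut out a neighborhood of the interior endpoint and prove that it is negligible. This paper is about a count made at that endpoint. Let $J(x)$ be the number of neighbors of $x$ whose branches pass through $x$. Its mean tends to $5/4$ \cite{PPR,KW}. We find the leading asymptotics of the joint moments of $J-5/4$. They are conformally covariant with exponent $2$, and each point carries a factor $\log N$.

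The count $J$ governs the heights of the Abelian sandpile \cite{Pr}, and the main application is to their correlations. The minimal height is given by determinants. Majumdar and Dhar \cite{MD1} computed its covariance, and D\"urre \cite{Du} proved that its moments are conformally covariant. The other three heights depend on connections in the tree. From calculations in the half-plane, Piroux and Ruelle \cite{PiR} and Jeng, Piroux and Ruelle \cite{JPR} conjectured that they are logarithmic partners of the minimal height in a field theory with $c=-2$. In particular they predicted a covariance of order $(\log r)^2r^{-4}$. Exact calculations confirm the conjecture when at most one of the heights is not minimal \cite{PGPR,PR}; see \cite{Liu} for a recent numerical study. To our knowledge, even the exponent $4$ was unproved for two non-minimal heights. We prove the predicted leading term for any heights, at any number of points and in any simply connected domain.

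The difficulty is one of cancellation. A site lies on a macroscopic branch with probability about $N^{-3/4}$, and this event changes the law of its height substantially. The effect we want to see has size about $N^{-2}$ per site. One could look for an exact formula, but the method of Kenyon and Wilson \cite{KW} used in \cite{PR} works with one distinguished face. We use it at one site only, with estimates uniform in the boundary conditions, and then show that these estimates survive conditioning on distant connections. The inside of a box can affect such connections only if three separate pieces of the tree cross the surrounding annulus. The probability of this has exponent $2$, which is exactly borderline. The one-site estimate determines the effect of three pieces up to a single number. That number is odd under reflection, and a determinant formula shows that it averages out. Convergence to SLE is not used.

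\subsection{Notation}
Edges have unit conductance, and $\tau(\mathcal G)$ is the number of spanning trees of a finite graph $\mathcal G$. We use Wilson's algorithm, the transfer current theorem and Rayleigh monotonicity as in \cite[Chapters 2 and 4]{LP}. Identifying two vertices multiplies $\tau$ by the effective resistance between them. Let $G$ be the inverse Laplacian with zero boundary value at a root. The all-minors theorem \cite{Ch} says that for signed measures $\mu_i,\nu_j$ on the vertices,
\begin{equation}\label{minors}
\tau\,\det\big[\langle\mu_i,G\nu_j\rangle\big]_{i,j\le l}=\sum\det[\mu_i(T_k)]_{i,k\le l}\,\det[\nu_j(T_k)]_{j,k\le l}.
\end{equation}
The sum is over spanning forests with $l$ trees $T_1,\dots,T_l$ besides the tree of the root.

A finite $V\subset\Z^2$ is \emph{simply connected} if it and its complement are connected. We identify the complement to a root $\partial$ and let $T$ be a uniform spanning tree. The \emph{branch} of a vertex is its path to $\partial$ in $T$. With $J(x)\le3$ as above, put
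\[
f_i(x)=\frac{\one\{J(x)\le i\}}{4-J(x)},\qquad i=0,1,2,3.
\]
Then $\sum_if_i=1$ and $J=2\sum_i if_i-3$, and $4f_0(x)$ is the indicator that $x$ is a leaf.

Given $h:V\to\{0,1,2,3\}$, declare $\partial$ burnt, and let a vertex $x$ burn once $4-h(x)$ of its edges lead to burnt vertices. If everything burns, $h$ is \emph{recurrent}. The same definition applies on any rooted graph, with the degree in place of $4$, and the number of recurrent configurations is $\tau$ \cite{Dh,MD2}. The sandpile measure is uniform on them. It has a weak limit as $V\uparrow\Z^2$ \cite{AJ}, under which $P_i$ denotes the probability of height $i$. One has $P_0=2(\pi-2)/\pi^3$ and $\sum_i iP_i=17/8$ \cite{MD1,PPR,KW}. We set $\varphi=f_0-P_0$ and
\[
\alpha_0=\alpha_1=1,\qquad \alpha_2=\frac{8-\pi}{2(\pi-2)},\qquad \alpha_3=-\frac{\pi+4}{2(\pi-2)}.
\]
These are the constants found in \cite{JPR}. We rederive them in Section~\ref{sec:one}.

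Write the Green's function of $D$ as $G_D(z,z')=-\frac1{2\pi}\log|z-z'|+H_D(z,z')$, and take $H_\C=0$. For distinct $z_1,\dots,z_n$, let $A_{kl}$ be the $2\times2$ matrix of mixed derivatives $\nabla_z\nabla_{z'}$ at $(z_k,z_l)$, of $G_D$ if $k\ne l$ and of $H_D$ if $k=l$. Define
\[
\Phi_D(z_1,\dots,z_n)=(-\pi)^n\sum_{\sigma\in\{1,2\}^n}\det\big[A_{kl}(\sigma_k,\sigma_l)\big]_{k,l\le n}.
\]
Expanding in cycles writes $\Phi_D$ in terms of traces of products of the $A_{kl}$. Under a conformal map $g$ these matrices transform by the chain rule, except for a traceless correction to $A_{kk}$. Hence
\[
\Phi_D(z_1,\dots,z_n)=\prod_k|g'(z_k)|^2\cdot\Phi_{g(D)}(g(z_1),\dots,g(z_n)).
\]
For example, $\Phi_D(z)$ is the inverse square of the conformal radius, and $\Phi_\C(z,z')=-\frac12|z-z'|^{-4}$.

Let $\Lambda_r=\{v\in\Z^2:|v|_\infty\le r\}$ and $S_r=\{v\in\Z^2:|v|_\infty=r\}$, and let $E_r$ be the set of edges with both ends in $\Lambda_r$. A \emph{wiring} $w$ of $\Lambda_r$ is a non-crossing partition of $S_r$ with one block marked as the root. Identifying each block gives a planar graph $\Lambda_r^w$, whose uniform spanning tree has law $\Prob^w$. If $\Lambda_r\subset V$, then $T\setminus E_r$ induces a wiring $w$, and the conditional law of $T\cap E_r$ is $\Prob^w$.

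For $r<s$, a \emph{leg} of the annulus $(r,s)$ is a component of $T\cap(E_s\setminus E_r)$ that meets both $S_r$ and $S_s$. Their number is $L(r,s)$. Shrinking the annulus cannot decrease it.

The \emph{pattern} $\xi$ of $\omega=T\cap E_r$ is the partition of $S_r$ induced by $\omega$. Let $\cT(\xi)$ be the set of forests in $E_r$ that have pattern $\xi$ and join every vertex to $S_r$. Whether these are spanning trees of $\Lambda_r^w$ depends only on $\xi$; if they are, write $\xi\sim w$. A linear combination $F$ of the $f_i(0)$ is a function $F(\omega,w)$. Define
\[
M_r^F(\xi)=\max_{w\sim\xi}\Big|\frac1{\#\cT(\xi)}\sum_{\omega\in\cT(\xi)}F(\omega,w)\Big|,\qquad
\|F\|_r=\max_w\E^w\big[M_r^F(\xi)\big].
\]
Thus $\|F\|_r$ is a seminorm that measures how much the mean of $F$ can be changed by conditioning on connections at distance $r$. The same notions are used around other centers. Constants $c,C$ and those implicit in $O(\cdot)$ depend at most on $n$.

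\subsection{Statements}
Let $V_N$ be simply connected, and suppose that the unions of unit squares centered in $V_N$, scaled by $1/N$, converge to $D$ in the Carath\'eodory sense. Let $z_1,\dots,z_n\in D$ be distinct and let $x_k=x_k(N)\in\Z^2$ satisfy $x_k/N\to z_k$.

\begin{thm}\label{main}
Let $i_1,\dots,i_n\in\{0,1,2,3\}$, and let $m$ of them be nonzero. Then, in $V_N$,
\begin{align*}
\lim_{N\to\infty}\frac{N^{2n}}{(\log N)^m}\,\E\prod_{k=1}^n\big(\one\{h(x_k)=i_k\}-P_{i_k}\big)&=P_0^n\,\alpha_{i_1}\cdots\alpha_{i_n}\,\Phi_D(z_1,\dots,z_n),\\
\lim_{N\to\infty}\frac{N^{2n}}{(\log N)^n}\,\E\prod_{k=1}^n\Big(J(x_k)-\frac54\Big)&=\Big(-\frac6{\pi^2}\Big)^n\Phi_D(z_1,\dots,z_n).
\end{align*}
The first limit also holds for the sandpile on $\Z^2$, with $D=\C$.
\end{thm}

\begin{cor}\label{cor}
For the sandpile on $\Z^2$ and $i,j\in\{1,2,3\}$, as $|x|\to\infty$,
\[
\Prob\{h(0)=i,\ h(x)=j\}-P_iP_j=-\frac{\alpha_i\alpha_jP_0^2}{2}\,\frac{(\log|x|)^2}{|x|^4}\Big[1+O\big((\log|x|)^{-1/2}\big)\Big].
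\]
Consequently $\Cov(h(0),h(x))\sim-\frac{9}{2\pi^4}(\log|x|)^2|x|^{-4}$.
\end{cor}

\begin{rem}
The conjecture of \cite{JPR} also describes the terms with fewer logarithms. We do not identify those.
\end{rem}

Both results come from the following uniform estimate.

\begin{prop}\label{quant}
Let $V$ be simply connected and $R\ge2$. Suppose that the boxes $x_k+\Lambda_R$, $k\le n$, are disjoint subsets of $V$. Then
\[
\E\prod_k\big(\one\{h(x_k)=i_k\}-P_{i_k}\big)=\alpha_{i_1}\cdots\alpha_{i_n}(\log R)^m\,\E\prod_k\varphi(x_k)+O\big(R^{-2n}(\log R)^{m-1/2}\big).
\]
The same holds with $f_{i_k}(x_k)$ in place of $\one\{h(x_k)=i_k\}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
We only need the moments of $\varphi$. These are known \cite{MD1,Du}, and we recall the computation. At each $x_k$ take the three edges pointing right, up and left, and let $Q$ be the $3\times2$ matrix of their directions. Given the other edges, the four ways for $x_k$ to be a leaf are equally likely. So $\E\prod_kf_0(x_k)=\det(I-\Theta)$, where $\Theta$ is the transfer current matrix of the chosen edges. The same holds for any subset of the sites.

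Write $\Theta=\Theta^0+\Theta'$, where $\Theta^0$ is block diagonal and each block has the values it takes on $\Z^2$:
\begin{equation}\label{block}
\begin{pmatrix}1/2&\kappa&\kappa'\\ \kappa&1/2&\kappa\\ \kappa'&\kappa&1/2\end{pmatrix},\qquad \kappa=\frac12-\frac1\pi,\quad\kappa'=\frac2\pi-\frac12.
\end{equation}
For one block, $\det(I-\Theta^0)=P_0$ and $Q^{\mathsf T}(I-\Theta^0)^{-1}Q=\pi I$. Discrete Green's functions converge together with their differences \cite[Section 3]{CS}. Hence the $(k,l)$ block of $N^2\Theta'$ tends to $QA_{kl}Q^{\mathsf T}$.

By inclusion-exclusion, $P_0^{-n}\E\prod_k\varphi(x_k)$ is the sum of those principal minors of $-(I-\Theta^0)^{-1}\Theta'$ whose index set meets every block. Only minors of size $n$ contribute at order $N^{-2n}$. This gives
\[
N^{2n}\,\E\prod_k\varphi(x_k)\to P_0^n\,\Phi_D(z_1,\dots,z_n).
\]
Now apply Proposition~\ref{quant} with $R\asymp N$. For $J$, use $J-\frac54=2\sum_i i(f_i-P_i)$ and $P_0\sum_i i\alpha_i=-3/\pi^2$.

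On $\Z^2$, let $V\uparrow\Z^2$ in Proposition~\ref{quant} and repeat the computation with the potential kernel. Its expansion \cite[Chapter 4]{LL} gives $\E[\varphi(0)\varphi(x)]=-\frac12P_0^2|x|^{-4}+O(|x|^{-5})$.
\end{proof}

Most of the work goes into the next proposition. It says that a non-minimal height is a multiple of $(\log R)\varphi$ up to a smaller error, even after conditioning on connections.

\begin{prop}\label{key}
Let $R\ge2$ be a power of two, and for $i=1,2,3$ let $F_i=f_i-P_i-\alpha_i(\log R)\varphi$. Then
\[
\|\varphi\|_R\le CR^{-2},\qquad\|F_i\|_R\le CR^{-2}\sqrt{\log R}.
\]
\end{prop}

We also need a sharp bound on crossings that is uniform in the boundary conditions.

\begin{prop}\label{legs}
There is $u>0$ such that for all powers of two $1\le r<s$ and all wirings $w$ of $\Lambda_s$,
\[
\Prob^w\{L(r,s)\ge3\}\le C(r/s)^2,\qquad\Prob^w\{L(r,s)\ge4\}\le C(r/s)^{2+u}.
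\]
\end{prop}

Section~\ref{sec:compare} deduces Proposition~\ref{quant} from these two. They are proved in Sections~\ref{sec:dec} and~\ref{sec:reg}, respectively.

\section{Comparing heights and trees}\label{sec:compare}

\subsection{Several sites}
Fix the data of Proposition~\ref{quant} and write $f^k=f_{i_k}(x_k)$. For $I\subset\{1,\dots,n\}$, an \emph{$I$-forest} is a spanning forest with one tree for $\partial$ and one for each $x_k$, $k\in I$. It is \emph{admissible} if $I$ can be ordered so that each $x_k$ has at least $4-i_k$ neighbors in the trees of $\partial$ and of the earlier sites.

Deleting from $T$ the first edge of the branch of each $x_k$, $k\in I$, gives an $I$-forest $T_I$. Every admissible forest arises in this way. Let $d(T_I)$ be the number of spanning trees that give the same forest, and put
\[
W_I=\frac{\one\{T_I\text{ is admissible}\}}{d(T_I)}.
\]
Thus $W_\emptyset=1$ and $W_{\{k\}}=f^k$. For one site the next lemma is due to Priezzhev \cite{Pr}. Its proof uses burning in stages, as in \cite{MD2,JW}.

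\begin{lemma}\label{forest}
$\Prob\{h(x_k)=i_k\text{ for all }k\in I\}=\E W_I$.
\end{lemma}

\begin{proof}
We must show that recurrent configurations with these heights and admissible forests are equal in number. Call the sites $x_k$, $k\in I$, marked. In the first stage the fire spreads from $\partial$ and spares the marked sites. Each later stage ignites the unburnt marked site of least index that has enough burnt neighbors, and lets the fire spread through unmarked sites. The configuration is recurrent exactly when this consumes $V$.

The stages then divide the graph into connected classes, one for $\partial$ and one for each marked site. Admissibility depends only on this division and holds for it. The division also determines the order of the stages.

Conversely, fix an admissible division. For an unmarked vertex $v$, subtract from $4-h(v)$ the number of edges from $v$ to earlier classes. The configuration $h$ produces the division if and only if, in every class, these numbers are positive and are the burning thresholds of a recurrent configuration on the induced graph. The number of such $h$ is the product of the tree counts of the classes. This is the number of $I$-forests with that division.
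\end{proof}

\begin{lemma}\label{factor}
Let $k\notin I$. If $i_k=0$, or if $L(1,R)\le2$ around $x_k$, then $W_{I\cup\{k\}}=W_If^k$.
\end{lemma}

\begin{proof}
Consider the tree of $x_k$ in $T_{I\cup\{k\}}$. Suppose first that it lies in $x_k+\Lambda_{R-1}$. Then it contains no neighbor of another marked site, and $x_k$ has $4-J(x_k)$ neighbors outside it. We may put $k$ last in any admissible order. Therefore $T_{I\cup\{k\}}$ is admissible if and only if $T_I$ is admissible and $J(x_k)\le i_k$. Also $d(T_{I\cup\{k\}})=(4-J(x_k))\,d(T_I)$. This proves the identity in this case. It also settles the case $i_k=0$, since both sides then vanish unless $x_k$ is a leaf.

Otherwise, restrict $T$ to $x_k+\Lambda_R$ and remove $x_k$. At most two of the resulting components join a neighbor of $x_k$ to the boundary of the box. One contains the parent of $x_k$, and the other belongs to the tree of $x_k$. Hence all $4-J(x_k)$ neighbors outside the tree of $x_k$ lie in one other tree. Passing to $T_I$ merges these two trees. If $J(x_k)\le i_k$, we may put $k$ immediately after the root of that other tree in any admissible order. So the two statements about admissibility and $d$ hold again.
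\end{proof}

\begin{proof}[Proof of Proposition~\ref{quant}]
Assume first that $R$ is a power of two. Put
\[
\Delta_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\,W_{I'}\prod_{k\in I\setminus I'}f^k.
\]
Then $\Delta_\emptyset=1$ and $|\Delta_I|\le2^n$. By Lemma~\ref{factor}, $\Delta_I=0$ unless $i_k\ne0$ and $L(1,R)\ge3$ around $x_k$ for every $k\in I$. M\"obius inversion and Lemma~\ref{forest} give
\begin{equation}\label{expand}
\E\prod_k\big(\one\{h(x_k)=i_k\}-P_{i_k}\big)=\sum_I\E\Big[\Delta_I\prod_{k\notin I}(f^k-P_{i_k})\Big].
\end{equation}

For $k\notin I$, let $F^k$ be any linear combination of the $f_i(x_k)$. Condition on the edges outside the boxes with $k\notin I$, and on the patterns $\xi_k$ of these boxes. This determines $\Delta_I$ and the wiring of each of these boxes. Their contents are independent and uniform on $\cT(\xi_k)$. Hence
\[
\Big|\E\Big[\Delta_I\prod_{k\notin I}F^k\Big]\Big|\le\E\Big[|\Delta_I|\prod_{k\notin I}M_R^{F^k}(\xi_k)\Big]\le CR^{-2|I|}\prod_{k\notin I}\|F^k\|_R.
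\]
For the second inequality, bound $|\Delta_I|$ by $2^n$ times the product of the indicators of three legs. Each factor then depends on one box only. Integrate over one box at a time, using Proposition~\ref{legs} for $k\in I$.

By Proposition~\ref{key}, the terms of \eqref{expand} with $I\ne\emptyset$ are $O(R^{-2n}(\log R)^{m-1})$. In the term $I=\emptyset$, substitute $f_i-P_i=\alpha_i(\log R)\varphi+F_i$ for each nonzero $i$. Every product containing some $F_i$ is $O(R^{-2n}(\log R)^{m-1/2})$, and the remaining product is the main term. For general $R$, round down to a power of two. This changes $\log R$ by $O(1)$, and $\E\prod_k\varphi(x_k)=O(R^{-2n})$.
\end{proof}

\subsection{One site}
The constants $\alpha_i$ enter through the following estimate. It is essential that the wiring be arbitrary.

\begin{lemma}\label{one}
For every $r\ge2$, every wiring $w$ of $\Lambda_r$, and $i=1,2,3$,
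\[
\E^w\varphi=O(r^{-2}),\qquad\E^wf_i=P_i+\alpha_i(\log r)\,\E^w\varphi+O\big(r^{-2}\sqrt{\log r}\big).
\]
\end{lemma}

The proof is in Section~\ref{sec:one}. It uses nothing from the intervening sections except Lemma~\ref{green}.

\section{Regularity estimates}\label{sec:reg}

\subsection{Potential estimates}
Let $\pk$ be the potential kernel of $\Z^2$, normalized so that $\pk(0)=0$ and $\pk(v)\sim\frac1{2\pi}\log|v|$. We use its expansion and the difference estimates for harmonic functions \cite[Chapters 4 and 6]{LL}.

\begin{lemma}\label{green}
Consider a finite connected graph in which the vertices of $\Lambda_{r-1}$ have their four lattice edges and no others. Let the root lie outside $\Lambda_{r-1}$.
\begin{enumerate}
\item[(i)] If $v,v'\in\Lambda_{r/2}$ are neighbors, then outside $v+\Lambda_{r/100}$ the function $G(\cdot,v)-G(\cdot,v')$ is $O(r^{-1})$ and has energy $O(r^{-2})$.
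\item[(ii)] The function $H(v,v')=G(v,v')+\pk(v-v')$ is harmonic in each variable. Its differences of total order $j=1,2,3$ are $O(r^{-j})$ on $\Lambda_{r/4}\times\Lambda_{r/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $U=G(\cdot,v)-G(\cdot,v')$. Let $U^0$ be $\pk(\cdot-v')-\pk(\cdot-v)$ multiplied by a smooth cutoff that equals one on $v+\Lambda_{r/8}$ and vanishes off $v+\Lambda_{r/4}$. The Laplacian of $U-U^0$ is supported in the box, has total mass zero, and is $O(r^{-3})$. By the Poincar\'e inequality in the box, $U-U^0$ has energy $O(r^{-2})$. It is harmonic near $v$, so its gradient is $O(r^{-2})$ on $v+\Lambda_{r/50}$.

Thus $U$ has oscillation $O(r^{-1})$ on the boundary of $v+\Lambda_{r/100}$. Outside that box $U$ is harmonic at every vertex, including the root, where it vanishes. The maximum principle gives (i). It then also gives $H(\cdot,v)-H(\cdot,v')=O(r^{-1})$ throughout $\Lambda_{r-1}$. The difference estimates give (ii).
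\end{proof}

A \emph{unit charge} is a difference of two probability measures. Let $U$ be the potential of a unit charge supported outside $\Lambda_{r-1}$. By (i), the symmetry of $G$ and the difference estimates,
\begin{equation}\label{grad}
|\nabla^jU|\le Cr^{-j}\min\{1,\osc U\}\quad\text{on }\Lambda_{r/4},\qquad j=1,2.
\end{equation}

By (ii), each edge in $\Lambda_{r/4}$ belongs to the tree with probability $\frac12+O(r^{-2})$. Every $\Prob^w$ is stochastically dominated by the uniform spanning tree $T^{\rm free}$ of $\Lambda_r$ with no identifications \cite[Sections 4.2 and 10.2]{LP}. So there is a coupling with $T\subset T^{\rm free}$ and
\begin{equation}\label{couple}
\E\,\#\big((T^{\rm free}\setminus T)\cap E_{r'}\big)\le C(r'/r)^2,\qquad r'\le r/4.
\end{equation}
The same holds if $T$ is the restriction to $E_r$ of the uniform spanning tree of $\Z^2$.

\subsection{Three legs}
Let $r<r_1<r_2<s$ and put $q=r_1/r_2$. We assume that $q$ is smaller than a suitable absolute constant. Let $a\subset E_{r_1}\setminus E_r$ and $b\subset E_s\setminus E_{r_2}$ be forests with exactly three legs each. Label these legs $X_1,X_2,X_3$ and $B_1,B_2,B_3$ counterclockwise.

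Let $\Gamma^b$ be $\Lambda_{r_2}$ with the vertices of $S_{r_2}$ identified according to the components of $b$. Form $\Gamma=\Gamma(a,b)$ from $\Gamma^b$ by removing $E_{r_1}$ and $\Lambda_{r_1-1}$, and identifying the vertices of $S_{r_1}$ according to $a$. The six legs are vertices of $\Gamma$. Write $\varrho$ and $\varrho^b$ for effective resistance in $\Gamma$ and $\Gamma^b$. Let $\cZ(a,b)$ count the spanning forests of $\Gamma$ with three trees, each containing one inner leg and one outer leg.

\begin{lemma}\label{three}
\begin{enumerate}
\item[(i)] Under $\Prob^w$ on $\Lambda_s$, condition on all edges outside $E_{r_2}\setminus E_{r_1}$. If $L(r,r_1)=L(r_2,s)=3$, the conditional probability that $L(r,s)=3$ is $O(q^2)$.
\item[(ii)] For distinct inner legs $X,Y$ and distinct outer legs $B,B'$,
\[
\cZ(a,b)=\tau(\Gamma)\,\varrho(X,Y)\Big[j(a,\{X,Y\})\,j'(b)+O\big(q^3\varrho^b(B,B')\big)\Big].
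\]
Here $j=O(1)$ does not depend on $b$ and is invariant under reflection in the first axis. The factor $j'=O(q^2\varrho^b(B,B'))$ does not depend on $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit charge $\mu$ on the inner legs, let $U_\mu$ be its potential in $\Gamma$, and put $|\mu|=\min\{1,\osc U_\mu\}$. For a unit charge $\nu$ outside $\Lambda_{r_2/2}$, let $U'_\nu$ be its potential in $\Gamma^b$, and define $|\nu|$ in the same way. For a charge $\delta_v-\delta_{v'}$, the oscillation is the resistance between $v$ and $v'$.

Put $\mu_i=\delta_{X_{i+1}}-\delta_{X_1}$ and $\nu_i=\delta_{B_{i+1}}-\delta_{B_1}$ for $i=1,2$. Three disjoint crossings of an annulus preserve cyclic order, and cyclic permutations of three objects are even. As in \cite{Fo,Ke}, it follows from \eqref{minors} that
\begin{equation}\label{det}
\cZ(a,b)=\tau(\Gamma)\det\big[\langle\nu_k,U_{\mu_i}\rangle\big]_{i,k\le2}.
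\end{equation}

Let $\chi$ be a smooth symmetric cutoff that vanishes on $\Lambda_{2r_1}$ and equals one off $\Lambda_{4r_1}$. Normalize $U_\mu$ to have mean zero on $S_{2r_1}$, and let $g$ be the Laplacian of $\chi U_\mu$ in $\Gamma^b$. Apply \eqref{grad} in boxes of radius comparable to $r_1$ around the origin's annulus $\Lambda_{4r_1}\setminus\Lambda_{2r_1}$. This shows that $g=O(|\mu|r_1^{-2})$. Also $g$ has total mass zero and is supported in $\Lambda_{5r_1}$. Green's identity gives $\langle\nu,U_\mu\rangle=\langle g,U'_\nu\rangle$. Put $p(\mu)=\sum_vg(v)v$. Taylor expansion and \eqref{grad} yield
\begin{equation}\label{dipole}
\begin{gathered}
\langle\nu,U_\mu\rangle=p(\mu)\cdot\nabla U'_\nu(0)+O(q^2|\mu||\nu|),\\
p(\mu)=O(r_1|\mu|),\qquad\nabla U'_\nu(0)=O(|\nu|/r_2).
\end{gathered}
\end{equation}

(i) If the event is possible, the conditional law is that of the uniform spanning tree of $\Gamma$ with two identifications. Each is between inner legs or between outer legs. Relabel cyclically so that $X_1,X_2$ are identified if any inner legs are, and likewise for $B_1,B_2$.

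Subtracting a multiple of $\mu_1$ from $\mu_2$ does not change \eqref{det}. We may therefore take $\mu_2$ to be the unit charge whose potential is the same at $X_1$ and $X_2$. Its oscillation is the resistance between $X_3$ and the merged pair. Do the same for $\nu_2$ in $\Gamma^b$. By \eqref{dipole},
\[
\cZ(a,b)\le Cq^2\,\tau(\Gamma)\,|\mu_1||\mu_2||\nu_1||\nu_2|.
\]

Make the identifications one at a time, inner ones first. The $i$th inner one multiplies the tree count by at least $|\mu_i|$. We claim that the $i$th outer one multiplies it by at least $c|\nu_i|$. Let $e=\osc U'_{\nu_i}$, which is also the energy of $U'_{\nu_i}$. The function $\chi\cdot(U'_{\nu_i}-U'_{\nu_i}(0))$ vanishes on $S_{r_1}$, so it respects all inner identifications. It has the same drop $e$ between the outer legs. By \eqref{grad} its energy is at most $2e+Cq^2|\nu_i|^2\le Ce$. Dirichlet's principle shows that the resistance in question is at least $ce$. This proves the claim, and (i) follows since all four factors $|\mu_i|,|\nu_i|$ are at most one.

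(ii) Return to the original charges, labeled so that $\{X_1,X_2\}=\{X,Y\}$ and $\{B_1,B_2\}=\{B,B'\}$. A superscript $0$ denotes a quantity computed with no identifications on $S_{r_2}$.

By \eqref{dipole}, $U_\mu$ has oscillation $O(q|\mu|)$ outside $\Lambda_{r_2/2}$, and similarly for $U^0_\mu$. Their difference is harmonic everywhere inside, including at the inner legs. So it has oscillation $O(q(|\mu|+|\mu|^0))$ there. Since $q$ is small, we obtain
\[
\varrho(X,Y)=\varrho^0(X,Y)\,(1+O(q)),\qquad p(\mu_i)=p^0(\mu_i)+O(qr_1|\mu_i|).
\]
Insert these estimates and \eqref{dipole} into \eqref{det}. This gives (ii) with
\[
j=\frac{p^0(\mu_1)\wedge p^0(\mu_2)}{r_1^2\,\varrho^0(X,Y)},\qquad j'=r_1^2\,\nabla U'_{\nu_1}(0)\wedge\nabla U'_{\nu_2}(0).
\]
Both wedge products are unchanged by cyclic relabeling. A reflection reverses the orientation of the plane and also the order of the labels, so it preserves $j$.
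\end{proof}

\subsection{Crossing estimates}
\begin{proof}[Proof of Proposition~\ref{legs}]
Let $p_k(l)$ be the supremum of $\Prob^w\{L(r,s)\ge k\}$ over powers of two with $s=2^lr$ and over wirings $w$. Put $p_k(0)=1$. These bounds multiply over disjoint concentric annuli, by conditioning from the outside in.

\emph{Step 1: many legs.} We use the following consequence of the crossing estimates of Aizenman, Burchard, Newman and Wilson \cite{ABNW}. In the uniform spanning tree of $\Z^2$, the maximal number of disjoint paths from $S_r$ to $S_{2r}$ is tight as $r$ varies. By \eqref{couple}, the same is true for the free tree on $\Lambda_{8r}$. By domination it is true uniformly over wirings of $\Lambda_{8r}$. Multiplying over annuli, we find $k_0$ such that
\[
p_{k_0}(l)\le C2^{-16l}.
\]

\emph{Step 2: a fourth leg.} We show that
\begin{equation}\label{four}
p_4(l)\le C2^{-4l}+C2^{-cl}p_3(l).
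\end{equation}
Put $r_1=2^{\lfloor l/4\rfloor}r$ and $r_2=2^{-\lfloor l/4\rfloor}s$. Except with probability $C2^{-4l}$, the annuli $(r,r_1)$ and $(r_2,s)$ have at most $k_0$ legs each. Condition on the edges outside the middle annulus, and assume this bound. Mark one vertex of $S_{r_1}$ or $S_{r_2}$ in each of these legs. Every leg of $(r,s)$ contains an inner mark and an outer mark.

Draw the wiring as a forest outside the box, so that the legs of $(r,s)$ are disjoint subtrees of a tree. Suppose there are at least four. Start with one, add the nearest other leg together with the path to it, and repeat once. The resulting subtree misses all remaining legs. So there are six marks such that
\begin{itemize}
\item[(a)] they lie in three distinct legs, with one inner and one outer mark in each;
\item[(b)] the subtree $\cS$ that they span is disjoint from a fourth leg.
\end{itemize}

Fix six marks. Property (a) is determined by $\cS$ and implies $L(r,s)\ge3$. Given $\cS$, generate the remaining edges by Wilson's algorithm rooted at $\cS$. If (b) holds, the fourth leg's crossing of the middle annulus lies in the union of the branches from two marks. The walk from one of these marks must reach radius $\sqrt{r_1r_2}$ without hitting $\cS$.

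When (a) holds, $\cS$ crosses the middle annulus. In each dyadic annulus that the walk passes, it has probability at least $c$ of closing a loop around the origin, and so of hitting $\cS$. Thus (b) has conditional probability at most $C2^{-cl}$. Summing over the boundedly many choices of marks gives \eqref{four}.

\emph{Step 3: three legs.} Put $v_k(l)=4^lp_k(l)$. On $\{L(r,s)=3\}$, let $i,i'\ge1$ be minimal with $L(r,2^ir)=3$ and $L(2^{-i'}s,s)=3$. Fix a large constant $l_0$. If $i+i'\le l-l_0$, Lemma~\ref{three}(i) bounds the probability of this pair by
\[
Cp_4(i-1)\,p_4(i'-1)\,4^{-(l-i-i')}.
\]
All remaining pairs with a given $i$ have total probability at most $p_4(i-1)\,p_4((l-l_0-i)^+)$. Therefore
\[
v_3(l)\le v_4(l)+C\sum_{i+i'\le l}v_4(i)v_4(i'),\qquad v_4(l)\le C4^{-l}+C2^{-cl}v_3(l).
\]
If $v_3(l)=O(2^{\theta l})$ with $\theta\ge c$, these inequalities give $v_3(l)=O(2^{(\theta-c/2)l})$. Starting from $\theta=2$, we reach $\theta<c$ in finitely many steps. Then $v_4$ decays exponentially, and so $v_3$ is bounded.
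\end{proof}

\section{Decoupling: proof of Proposition~\ref{key}}\label{sec:dec}
Let $F$ be $\varphi$ or one of the $F_i$. We use three properties of $F$. It depends only on $T\cap E_1$ and the wiring of $\Lambda_1$. Changing that wiring changes $F$ by at most one. Finally, $F$ is invariant under reflection in the first axis. Put
\[
\varepsilon(r)=r^{-2}+\max_w|\E^wF|,
\]
where the maximum is over wirings of $\Lambda_r$.

\begin{lemma}\label{step}
There are $\beta>0$ and $C$ such that, if $r$ and $K^{1/8}$ are powers of two and $K$ is large,
\[
\|F\|_{Kr}\le C\varepsilon(r)+CK^{-2-2\beta}\|F\|_r.
\]
\end{lemma}

This implies Proposition~\ref{key}. Indeed, fix $K$ so large that $CK^{-2-2\beta}\le K^{-2-\beta}$. Iterate from radius $R$ down to a radius below $K$, where $\|F\|_r\le\sup|F|\le C\log R$. This gives
\[
\|F\|_R\le C\sum_{1\le l\le\log_KR}K^{-(2+\beta)l}\,\varepsilon(RK^{-l})+CR^{-2-\beta}\log R.
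\]
By Lemma~\ref{one}, $\varepsilon(r)\le Cr^{-2}$ for $F=\varphi$. For $F=F_i$ and $r\le R$, it gives $\varepsilon(r)\le Cr^{-2}(\log(R/r)+\sqrt{\log R})$. Summing proves the proposition.

\begin{proof}[Proof of Lemma~\ref{step}]
Put $s=Kr$, $r_1=K^{1/8}r$ and $r_2=K^{7/8}r$, so that $q=K^{-3/4}$. Write $\varepsilon=\varepsilon(r)$. Fix a wiring $w$ of $\Lambda_s$. For each $\xi\sim w$, choose $w_\xi\sim\xi$ attaining the maximum in $M_s^F(\xi)$. Then
\begin{equation}\label{sum}
\E^w[M_s^F]=\frac1{\tau(\Lambda_s^w)}\sum_{\xi\sim w}\Big|\sum_{\omega\in\cT(\xi)}F(\omega,w_\xi)\Big|.
\end{equation}
Write $\omega=\omega_0\cup\eta$, where $\omega_0=\omega\cap E_r$. We divide the configurations into three classes and estimate their contributions separately.

\medskip
\emph{Extra legs.} Suppose that $L(r,s)\ge3$ and that $L(r,r_1)$ or $L(r_2,s)$ is at least four. This event depends only on $\eta$. By Proposition~\ref{legs}, its probability is at most $CK^{-2-u/8}$. Group the terms of \eqref{sum} by $\eta$ and the pattern $\xi_0$ of $\omega_0$, which together determine $\xi$. The mean of $F$ over a group is at most $M_r^F(\xi_0)$ in absolute value. Conditioning on $\eta$, we see that the contribution is at most $CK^{-2-u/8}\|F\|_r$.

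\medskip
\emph{Forced connections.} Among the remaining configurations, take those with at most two legs. Take also those with three legs of which $\omega_0$ joins all or none. Group the terms by $\eta$ and $\xi$. Together with $w_\xi$, the forest $\eta$ induces a wiring of $\Lambda_r$. In these cases every spanning tree for that wiring joins the legs in the same way, and so gives the same $\xi$. Each group therefore consists of all spanning trees for one wiring. The contribution is at most $\varepsilon$.

\medskip
\emph{One joined pair.} It remains to treat configurations with $L(r,s)=L(r,r_1)=L(r_2,s)=3$ in which $\omega_0$ joins exactly two legs. Let $a$ and $b$ be the parts of $\eta$ in the annuli $(r,r_1)$ and $(r_2,s)$.

Fix $a$ and an ordering $X,Y,Z$ of its legs. Let $\mathcal O_{XY}=\mathcal O_{YX}$ be the set of $\omega_0$ such that $\omega_0\cup a$ is a forest that joins every vertex of $\Lambda_r$ to a leg, joins $X$ to $Y$, and joins $Z$ to neither. Put
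\[
t(a)=\#\mathcal O_{XY}+\#\mathcal O_{YZ}+\#\mathcal O_{ZX}.
\]
Only $a$ with $t(a)>0$ matter. Define two wirings of $\Lambda_r$ from the components of $a$. In $w^+$ merge $Z$ with $Y$, and in $w^-$ merge $Z$ with $X$. In both, the root is the block containing $Y$. Every wiring that occurs in this class has one of these forms. Set
\[
\Sigma^\pm(X,Y)=\sum_{\omega_0\in\mathcal O_{XY}}F(\omega_0,w^\pm).
\]

The spanning trees for $w^+$ form the set $\mathcal O_{XY}\cup\mathcal O_{XZ}$. Those for $w^-$ form $\mathcal O_{XY}\cup\mathcal O_{ZY}$. Also $\mathcal O_{XY}$ is a union of sets $\cT(\xi_0)$. Hence
\begin{equation}\label{rel}
\begin{gathered}
|\Sigma^+(X,Y)+\Sigma^+(X,Z)|\le\varepsilon t(a),\qquad|\Sigma^-(X,Y)+\Sigma^-(Z,Y)|\le\varepsilon t(a),\\
|\Sigma^+(X,Y)|\le\|F\|_r\,t(a).
\end{gathered}
\end{equation}

Next we compare $\Sigma^+$ and $\Sigma^-$. Remove $E_1$ from $\omega_0\cup a$. If $X$ and $Y$ are still connected, $w^+$ and $w^-$ induce the same wiring on $\Lambda_1$. Otherwise the components of $X$ and $Y$ both meet $S_1$. The two induced wirings can then differ only if the component of $Z$ meets $S_1$ too, and this forces $L(1,r)\ge3$. By Proposition~\ref{legs},
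\begin{equation}\label{pm}
|\Sigma^+(X,Y)-\Sigma^-(X,Y)|\le Cr^{-2}t(a).
\end{equation}

By \eqref{rel} and \eqref{pm}, replacing either argument of $\Sigma^\pm$ by the third leg changes its sign, up to an error $O(\varepsilon t(a))$. Let $\sgn(X,Y)$ be $1$ if $Y$ follows $X$ counterclockwise, and $-1$ otherwise. Put
\[
\gamma(a)=\frac16\sum_{X\ne Y}\sgn(X,Y)\,\Sigma^+(X,Y).
\]
We conclude that
\begin{equation}\label{circ}
\Sigma^\pm(X,Y)=\sgn(X,Y)\,\gamma(a)+O(\varepsilon t(a)),\qquad|\gamma(a)|\le\|F\|_r\,t(a).
\end{equation}
Moreover, $\gamma(a)$ changes sign when $a$ is reflected.

Now fix $b$. For this class to occur, $b$ and $w$ must join exactly two outer legs, say $B$ and $B'$. There are then two possible patterns $\xi$, according to which of $B,B'$ is joined through the inside to the third leg. Fix one. The wiring $w_\xi$ decides which leg of the pair joined inside is nearer to the root.

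Each of the $\cZ(a,b)$ choices of the middle edges matches inner and outer legs cyclically. So they all give the same value of $\sgn(X,Y)$. By \eqref{circ}, the sum of $F(\omega,w_\xi)$ over the configurations with this $b$ and $\xi$ is
\begin{equation}\label{block2}
\pm\sum_a\cZ(a,b)\gamma(a)+O\Big(\varepsilon\sum_a\cZ(a,b)t(a)\Big).
\end{equation}

Let $\E^b$ denote expectation for the uniform spanning tree of $\Gamma^b$. For $\omega_0\in\mathcal O_{XY}$, this tree restricts to $\omega_0\cup a$ on $E_{r_1}$ with probability
\[
\tau(\Gamma(a,b))\,\varrho(X,Y)/\tau(\Gamma^b).
\]
Define $\Psi(\omega_0\cup a)=j(a,\{X,Y\})\gamma(a)/t(a)$ on such configurations, and $\Psi=0$ on all others. Then $|\Psi|\le C\|F\|_r$. Lemma~\ref{three}(ii) gives
\begin{align*}
\sum_a\cZ(a,b)t(a)&\le Cq^2\,\tau(\Gamma^b)\varrho^b(B,B'),\\
\Big|\sum_a\cZ(a,b)\gamma(a)\Big|&\le C\big(q^2|\E^b\Psi|+q^3\|F\|_r\big)\,\tau(\Gamma^b)\varrho^b(B,B').
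\end{align*}

The function $\Psi$ is odd under reflection, so it has mean zero for the free tree on $\Lambda_{r_2}$. By \eqref{couple}, $|\E^b\Psi|\le Cq^2\|F\|_r$. Hence \eqref{block2} is at most
\[
C(\varepsilon+q^3\|F\|_r)\,\tau(\Gamma^b)\varrho^b(B,B')
\]
in absolute value. Finally, $\tau(\Gamma^b)\varrho^b(B,B')$ is the number of spanning trees of $\Lambda_s^w$ whose outer part is $b$. Summing over $b$, this class contributes at most $C\varepsilon+CK^{-9/4}\|F\|_r$ to \eqref{sum}.
\end{proof}

\section{Proof of Lemma~\ref{one}}\label{sec:one}
We must show that $\E^w\varphi=O(r^{-2})$ and that $\E^wf_i-P_i$ equals $\alpha_i(\log r)\E^w\varphi$ up to $O(r^{-2}\sqrt{\log r})$. We may assume that $r$ is large. Work on $\Lambda_r^w$, with root $\partial$. All counts in this section are divided by $\tau(\Lambda_r^w)$.

\medskip
\emph{Local values.} Let $y_1=(1,0),y_2,y_3,y_4$ be the neighbors of $0$ in counterclockwise order, with indices modulo four. Let $e_j$ be the edge from $0$ to $y_j$, and put
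\[
U_j=G(\cdot,0)-G(\cdot,y_j),\qquad\Theta_{jk}=U_j(0)-U_j(y_k).
\]
Write $U_j=U_j^0+U_j^1$, where $U_j^0=\pk(\cdot-y_j)-\pk$. By Lemma~\ref{green}(ii), there are a vector $\mathbf v=O(r^{-1})$ and a matrix $A=O(r^{-2})$ such that, for $x\in\Lambda_{r/5}$,
\begin{equation}\label{taylor}
U_j^1(0)=-y_j\cdot\mathbf v+O(r^{-2}),\qquad\nabla U_j^1(x)=-A^{\mathsf T}y_j+O\big((1+|x|)r^{-3}\big).
\end{equation}
In particular $\Theta_{jk}=\Theta^0_{jk}+y_j\cdot Ay_k+O(r^{-3})$, with the values $\Theta^0_{jk}$ of \eqref{block}. Expanding $\E^wf_0=\det(I-\Theta)$ on three edges gives
\begin{equation}\label{phi}
\E^w\varphi=-\pi P_0\tr A+O(r^{-3}).
\end{equation}
This proves the first assertion.

Write $x\approx x'$ if $x-x'$ is an absolute constant plus $O(r^{-2}\sqrt{\log r})$. Put $\ell=(\tr A)(\log r)/(2\pi)$. Then \eqref{phi} gives
\begin{equation}\label{ell}
(\log r)\,\E^w\varphi\approx-8\kappa\ell.
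\end{equation}

Call a quantity \emph{elementary} if it is a fixed rotation-invariant rational function of the $U_j(0)$ and $\Theta_{jk}$ that is regular at their values on $\Z^2$. An elementary quantity is $\approx0$. Indeed, the term linear in $\mathbf v$ vanishes by invariance under rotation through $\pi$, and all other corrections are $O(r^{-2})$.

\medskip
\emph{Reduction to two sums.} Consider spanning forests with two trees, rooted at $0$ and $\partial$. Let $\cN_k$ count those with exactly $k$ neighbors of $0$ in the tree of $\partial$. Each of them arises from $k$ spanning trees, so
\[
\E^wf_i=\sum_{k\ge4-i}\cN_k.
\]
Split $\cN_2=\cN^{\rm adj}+\cN^{\rm opp}$ according to the positions of the two neighbors. Let $m(j,k,\dots)$ count the forests in which $y_j,y_k,\dots$ all belong to the tree of $\partial$. Then
\begin{equation}\label{twosums}
\sum_jm(j,j+1)=4\cN_4+2\cN_3+\cN^{\rm adj},\qquad\sum_jm(j,j+1,j+2)=4\cN_4+\cN_3.
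\end{equation}
We know that $\cN_4\approx0$. We claim that also
\begin{equation}\label{opp}
2\cN^{\rm opp}\approx\cN^{\rm adj}.
\end{equation}

To see this, remove the vertex $0$ and consider spanning forests in which every tree contains some $y_j$. Each gives a non-crossing partition of the four neighbors, with $\partial$ attached to one part. Let $n_1$ count those with two parts of size two. Among those with three parts, let
\begin{itemize}
\item $n_2$ count those in which $\partial$ is attached to an adjacent pair;
\item $n_3$ count those in which $\partial$ is attached to an opposite pair;
\item $n_4$ count those with an adjacent pair to which $\partial$ is not attached.
\end{itemize}
Restoring $0$ gives $\cN^{\rm adj}=2n_1+n_2$ and $\cN^{\rm opp}=n_3$. Counting the ways to restore $0$ in a spanning tree, and using \eqref{minors} for the second line, we get
\begin{align*}
2n_1&=2\,\Prob^w\{\deg_T0=2,\text{ edges opposite}\}-\Prob^w\{\deg_T0=2,\text{ edges adjacent}\},\\
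n_2+n_4&=\sum_j\det[\Theta_{kl}]_{k=j,j+1,j+2;\ l=j,j+1,j+3},\\
2n_3+n_4&=\sum_j\Prob^w\{e_j\text{ starts the branch of }0,\ e_{j\pm1}\in T,\ e_{j+2}\notin T\}.
\end{align*}
The first two right sides are elementary. So is the third. Indeed, $U_j(0)$ is the probability that $e_j$ starts the branch of $0$, and contracting or deleting $e_k$ adds to $G$ the kernel $U_k\otimes U_k$ times $-1/\Theta_{kk}$ or $1/(1-\Theta_{kk})$. Subtracting the first two lines from the third gives \eqref{opp}.

\medskip
\emph{An exact formula.} The next identity is a case of the method of Kenyon and Wilson \cite{KW}. Take a dual path from the face between $e_j$ and $e_{j+1}$ to a face with a corner in the root block. Assume that it crosses no edge at $0$. Orient each edge $(g^-,g^+)$ that it crosses from its right to its left, and put
\[
\Omega(U,U')=\sum_g\big[U(g^-)U'(g^+)-U(g^+)U'(g^-)\big].
\]
We claim that
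\begin{equation}\label{zip}
m(j,j+1)=\Theta_{j,j+1}-\Omega(U_j,U_{j+1}).
\end{equation}

Consider all spanning forests with two trees, and call the tree not containing $\partial$ free. By \eqref{minors}, $\Theta_{j,j+1}=m(j,j+1)+m'$, where $m'$ counts forests whose free tree contains $y_j$ and $y_{j+1}$ but not $0$. Again by \eqref{minors}, $\Omega(G(\cdot,x),G(\cdot,x'))$ is a sum over forests whose free tree contains $x$ and $x'$. The summand is the net number of crossings of the dual path by the tree path from $x$ to $x'$. Expand $\Omega(U_j,U_{j+1})$ into four such sums. A forest can contribute only if at least two of $0,y_j,y_{j+1}$ are in its free tree.
\begin{itemize}
\item If all three are, the contributions cancel by additivity.
\item Suppose that $0$ and just one of the two neighbors are. Close the tree path between them by their edge. The other neighbor is a corner of the initial face and is joined to $\partial$ off this cycle. So the cycle does not separate the ends of the dual path, and the contribution is zero.
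\item Suppose that only the two neighbors are. Close the path between them through $0$. The initial face is on the left of this cycle, while $0$ is joined to $\partial$ on its right. The contribution is one.
\end{itemize}
Thus $\Omega(U_j,U_{j+1})=m'$, which proves \eqref{zip}.

The same proof applies to $e_j$ and $e_{j+2}$ in the graph with $e_k$ deleted, where $k=j+1$. In that graph, if $y_j$ and $y_{j+2}$ are in the tree of $\partial$, then so is $y_k$, by planarity. Deletion multiplies $\tau$ by $1-\Theta_{kk}$ and adds $\Theta_{lk}U_k/(1-\Theta_{kk})$ to each $U_l$. Hence
\begin{equation}\label{zip2}
\begin{split}
m(j,k,j+2)={}&(1-\Theta_{kk})\big[\Theta_{j,j+2}-\Omega(U_j,U_{j+2})\big]+\Theta_{jk}\Theta_{k,j+2}\\
&-\Theta_{jk}\,\Omega(U_k,U_{j+2})-\Theta_{k,j+2}\,\Omega(U_j,U_k).
\end{split}
\end{equation}

\medskip
\emph{The logarithm.} Let the dual path first run straight in the direction $y_j$ for $\lfloor r/8\rfloor$ steps. The identities hold for every continuation, so we may average over continuations. Choose a random one that avoids $\Lambda_{r/20}$ and fans out near its two ends, so that the squares of its expected crossing numbers sum to $O(\log r)$. By Lemma~\ref{green}(i) and Cauchy--Schwarz, its mean contribution to any $\Omega(U_k,U_l)$ is $O(r^{-2}\sqrt{\log r})$.

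For the straight part, rotate so that it crosses the edges from $(t,0)$ to $(t,1)$. Write $y_k=(y_k',y_k'')$. The value of $U_k^0$ at $(t,0)$, and its difference along this edge, are
\[
-\frac{y_k'}{2\pi t}+O(t^{-2})\qquad\text{and}\qquad-\frac{y_k''}{2\pi t^2}+O(t^{-3}).
\]
Combine these with \eqref{taylor}. The terms of $\Omega(U_k,U_l)$ involving only $U^0$ sum to a constant plus $O(r^{-2})$. Those involving only $U^1$ sum to $O(r^{-2})$. In the mixed terms, the values $U^1(0)$ give a fixed linear function of $\mathbf v$ plus $O(r^{-2})$. What remains of the mixed terms at the $t$th edge is
\[
\frac{(y_k\wedge y_l)\tr A}{2\pi t}+O(r^{-2}t^{-2}+r^{-3}).
\]
Therefore, after averaging, $\Omega(U_k,U_l)\approx(y_k\wedge y_l)\,\ell$ plus a linear function of $\mathbf v$.

When we sum \eqref{zip} or \eqref{zip2} over $j$, the terms linear in $\mathbf v$ cancel between $j$ and $j+2$. We obtain
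\[
\sum_jm(j,j+1)\approx-4\ell,\qquad\sum_jm(j,j+1,j+2)\approx-8\kappa\ell.
\]
By \eqref{twosums} and \eqref{opp}, $\cN_3\approx-8\kappa\ell$ and $\cN_2\approx\frac32(16\kappa-4)\ell$. Hence
\[
\E^wf_1\approx-8\kappa\ell,\qquad\E^wf_2\approx(16\kappa-6)\ell,\qquad\E^wf_3\approx(6-8\kappa)\ell.
\]
Comparison with \eqref{ell} gives the coefficients $1$, $\frac3{4\kappa}-2$ and $1-\frac3{4\kappa}$. These are $\alpha_1,\alpha_2,\alpha_3$. Finally, average over the wirings induced by a large box and let $r\to\infty$. By Lemma~\ref{forest}, the constant terms are the $P_i$.\qed

\end{document}
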